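\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{inttheorem}[1]{\par\medskip\noindent\textbf{Theorem #1.}\ \itshape}{\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ver}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{SYZYGY FUNCTORS \\ HAVE TORSION AT EVERY PRIME}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The syzygies of determinantal ideals are strict polynomial functors over the
integers. We prove that they have torsion at every prime: for each $p$ and each
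$t\geq2$, the ideal of $t\times t$ minors of a large generic matrix has different
Betti numbers in characteristics $p$ and $0$. For $2\times2$ minors the torsion is
found in the top cross-effect. Thus every prime occurs in the homology of
chessboard complexes, and every odd prime in the homology of matching complexes.
The odd torsion classes are explicit, and are detected by evaluating the functors
in a Verlinde category.
\end{abstract}

\bigskip\noindent
Over the rationals, the \emph{polynomial functors} of Eilenberg \& Mac Lane
\cite{EM} and the \emph{strict polynomial functors} of Friedlander \& Suslin
\cite{FS} are sums of Schur functors. Over the integers, a functor of degree $n$ may
depart from this picture at any prime up to $n$. Xantcha \cite{X} studies one such
departure, the gap between the two notions. We keep his setting and turn to
another, the torsion in the functors that arise in nature.

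Two families have shaped the integral theory. One is the homology of
Eilenberg--Mac Lane spaces, whose torsion was computed by Cartan. The other consists
of the syzygies of determinantal ideals, which motivated the characteristic-free
Schur functors of Akin, Buchsbaum \& Weyman \cite{ABW}. These syzygies are known
rationally by Lascoux \cite{Las} and J\'ozefiak, Pragacz \& Weyman \cite{JPW}. Our
question is: \emph{At which primes do they have torsion?}

Hashimoto \cite{Has} discovered $3$-torsion for generic matrices, and Andersen
\cite{And} found $5$-torsion for symmetric ones. For $2\times2$ minors, the top
cross-effects are the homology groups of the \emph{chessboard complexes} $M_{a,b}$
and the \emph{matching complexes} $M_n$; see Reiner \& Roberts \cite{RR}. Their
$3$-torsion was studied by Bouc \cite{Bouc} and Shareshian \& Wachs \cite{SW}.
Jonsson \cite{Jon}, largely by computer, found $p$-torsion in $M_n$ for
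$$
(p,n)=(5,14),\ (7,23),\ (11,47),\ (13,62),
$$
among other cases, and left open whether every odd prime occurs. To our knowledge,
no prime above $13$ was known to occur in either family of complexes, and no
$2$-torsion had been found. We prove that Jonsson's sequence goes on for ever:

\begin{inttheorem}{\ref{T: Matching}}
Let $p=2m+1$ be a prime. The group $\tilde H_{m(m+3)/2-1}(M_{m^2+4m+2};\Z)$ contains
an element of order $p$. If $p\geq7$, the homology of $M_n$ contains such an element
for every $n\geq p(p+1)$.
\end{inttheorem}

The torsion is carried by joins of very simple cycles (Theorem \ref{T: Cycles}).
These lie in chessboard complexes, where a separate argument reaches the prime $2$
as well:

\begin{inttheorem}{\ref{T: Chessboard}}
Every prime occurs as torsion in the homology of a chessboard complex. For odd $p$
it occurs in $M_{p^2,p^2}$, and $2$ occurs in $M_{13,10}$.
\end{inttheorem}

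Our classes come in infinite families, whose degrees grow faster than
characteristic $0$ allows. This lets us pass to minors of any size:

\begin{inttheorem}{\ref{T: Betti}}
Let $p$ be a prime and $t\geq2$. For all large $N$, the ideal of $t\times t$ minors
of a generic $N\times N$ matrix has a Betti number that is larger in characteristic
$p$ than in characteristic $0$. For odd $p$, the same holds for a generic symmetric
matrix.
\end{inttheorem}

So there is no prime at which these ideals all have characteristic-free minimal
resolutions. We do not settle whether matching complexes have $2$-torsion.

The method is to take the homology of the whole symmetric group, with coefficients
in the chain complex tensored with a well-chosen module. This operation preserves
connectivity, so a class that survives in low degree forces homology where there is
none rationally. For odd $p$, the modules come from the Verlinde category of
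$\GL_{(p-1)/2}$. The surviving class is suggested by Ostrik's Frobenius functor
\cite{Ost} and by Etingof's observation \cite{Eti} that Koszul complexes fail to be
exact in such categories. The comparison of degrees with weights is in the spirit
of Galatius, Kupers \& Randal-Williams \cite{GKRW}. For $p=2$, we use spin modules.

\section{Syzygy Functors}

Let $V$ and $W$ be finitely generated free abelian groups, and write $S$ and
$\Lambda$ for symmetric and exterior powers. The \textbf{syzygy functors} are the
homology of the Koszul complexes with $j$th terms
$$
\Lambda^j(V\otimes W)\otimes S^{a-j}V\otimes S^{b-j}W
\qquad\text{and}\qquad
\Lambda^j(S^2V)\otimes S^{n-2j}V .
$$
Let $\F$ be a field, $R$ the polynomial ring over $\F$ in the entries of a generic
matrix or a generic symmetric matrix, and $I_t$ the ideal of $t\times t$ minors.
After tensoring with $\F$, the first complex, for $a=b$, computes
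$\Tor_j^R(R/I_2,\F)_a$ in the generic case. The second, for even $n$, computes
$\Tor_j^R(R/I_2,\F)_{n/2}$ in the symmetric case.

The top cross-effect of either complex is its multilinear summand, for $V=\Z^a$ and
$W=\Z^b$, or for $V=\Z^n$. It has a combinatorial description \cite{RR}. The
\textbf{matching complex} $M_n$ has as simplices the sets of pairwise disjoint edges
of the complete graph on $n$ vertices. The \textbf{chessboard complex} $M_{a,b}$ is
defined likewise from the complete bipartite graph on $a$ \emph{rows} and $b$
\emph{columns}. The top cross-effects are the augmented oriented chain complexes
$C(M_{a,b})$ and $C(M_n)$, \emph{graded by the number of edges}. We accordingly put
$$
h_j(M)=H_j(C(M))=\tilde H_{j-1}(M).
$$

All that we need from characteristic $0$ is a vanishing theorem. Part (a) is due to
Bouc \cite{Bouc}, part (b) to Friedman \& Hanlon \cite{FH}, and part (c) follows
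from the resolutions of \cite{Las} and \cite{JPW}; see \cite{Wey}, Sections 6.1
and 6.3.

\begin{theorem}\label{T: Rational}
\leavevmode
\begin{enumerate}
\item[\upshape(a)] $h_j(M_n;\Q)=0$ if $(n-2j)^2>n$.
\item[\upshape(b)] $h_j(M_{a,b};\Q)=0$ if $(a-j)(b-j)>j$.
\item[\upshape(c)] In characteristic $0$, for a generic or generic symmetric matrix
of any size, $\Tor_j^R(R/I_{r+1},\F)$ vanishes in degrees above $j+r\sqrt j$.
\end{enumerate}
\end{theorem}

\section{Hook Cycles}

Chains on disjoint sets of vertices can be multiplied by concatenating their edges.
This \textbf{join} takes cycles in $M_n$ and $M_{n'}$ to a cycle in $M_{n+n'}$.

\begin{definition}
For $\alpha\geq0$, the \textbf{hook cycle} on the $2\alpha+1$ vertices
$u_0,\dots,u_\alpha$, $v_1,\dots,v_\alpha$ is
$$
\eta_\alpha=\sum_\sigma \sgn(\sigma)\,[u_{\sigma(1)}v_1,\dots,u_{\sigma(\alpha)}v_\alpha]
\in C_\alpha(M_{2\alpha+1}),
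$$
where $\sigma$ runs over the permutations of $\{0,\dots,\alpha\}$.
\end{definition}

Deleting an edge leaves two of the $u_i$ unmatched, so the terms of
$\partial\eta_\alpha$ cancel in pairs. This is the fundamental cycle of
$M_{\alpha+1,\alpha}$, as used in \cite{SW}. In particular, $\eta_0$ is the empty
matching on one vertex.

From here until the end of Section \ref{A: Odd}, we fix an odd prime
$$
p=2m+1,
$$
and $\F$ is an algebraic closure of $\F_p$.

\begin{lemma}\label{L: Simplex}
The inclusion $C_0(M_p;\F)\to C(M_p;\F)$ factors through a complex $\Delta$ of
$\F\Sigma_p$-modules whose homology is concentrated in degree $m$. The image of this
homology is spanned by the translates of $\eta_m$.
\end{lemma}

\begin{proof}
Let $\Delta_a=\Lambda^a(\F^p)$, for $0\leq a\leq m$, with the differential of the
full simplex on $p$ vertices. For distinct vertices $u_1,\dots,u_a$, put
$u=u_1\wedge\dots\wedge u_a$ and
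$$
\phi_a(u)=\sum[u_1v_1,\dots,u_av_a],
$$
summed over all sequences of distinct vertices $v_i$ outside $\{u_1,\dots,u_a\}$.

In $\phi_{a-1}(\partial u)$, a term with an edge $u_iu_l$ arises twice, with opposite
signs. Hence $\phi_{a-1}(\partial u)=\sum_i(-1)^{i-1}\psi_i$, where $\psi_i$ is the sum
of the matchings of all the $u_l$ except $u_i$ with vertices outside
$\{u_1,\dots,u_a\}$. On the other hand, each term of $\psi_i$ extends in $p-2a+1$ ways
to a term of $\phi_a(u)$. Therefore
$$
\partial\phi_a=(p-2a+1)\,\phi_{a-1}\partial .
$$
The scalar is non-zero for $1\leq a\leq m$. After rescaling, $\phi$ is a chain map that
is the identity in degree $0$. The only homology of $\Delta$ is
$\partial\Lambda^{m+1}(\F^p)$, in degree $m$. For $a=m+1$, the formula for
$\phi_{a-1}(\partial u)$ gives $\pm\eta_m$.
\end{proof}

\section{The Verlinde Category}

Let $V=\F^m$. The \textbf{Verlinde category} $\Ver$ is the quotient of the category of
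tilting modules for $\GL_m$ by its negligible morphisms. It is a semisimple symmetric
tensor category, and the quotient functor $\Phi$ is linear and symmetric monoidal. We
use the following standard facts (\cite{GM}, \cite{AP}, \cite{Mat}, and \cite{Jan} for
the linkage principle). A dominant weight $\lambda$ lies in the \textbf{alcove} if
$\lambda_1-\lambda_m\leq p-m=m+1$.

\begin{itemize}
\item A module whose dominant weights all lie in the alcove is a direct sum of simple
tilting modules $L(\lambda)$. The objects $V_\lambda=\Phi L(\lambda)$, for $\lambda$ in
the alcove, are the simple objects of $\Ver$.
\item The product $V_\lambda\otimes\Lambda^eV$ is given by Pieri's rule, with the
weights outside the alcove omitted.
\item As a representation of $\Sigma_n$ in $\Ver$, we have
$V^{\otimes n}=\bigoplus V_\lambda\otimes D^\lambda$. The sum is over the partitions of
$n$ in the alcove, and $D^\lambda$ is the simple module in James's labelling \cite{Jam}.
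\end{itemize}

Put $J=V_{(m+2,1^{m-1})}$. This object is invertible, and
\begin{equation}\label{E: Rotation}
J\otimes V_\lambda=V_{(\lambda_m+m+2,\ \lambda_1+1,\ \dots,\ \lambda_{m-1}+1)} .
\end{equation}
Indeed, the right-hand side defines a permutation of the alcove that commutes with
Pieri's rule. The exterior powers and the inverse determinant generate the Grothendieck
ring, so this permutation is multiplication by the image of $1$.

Call a partition \textbf{small} if it fits in an $m\times m$ square.

\begin{lemma}\label{L: Types}
If $\lambda$ and $\mu$ are small and $V_\lambda\otimes J^s\cong V_\mu\otimes J^t$, then
$s=t$ and $\lambda=\mu$.
\end{lemma}

\begin{proof}
If $s>t$, then $V_\mu\cong V_\lambda\otimes J^{s-t}$, and $\mu_1\geq m+2$ by
\eqref{E: Rotation}. The case $s<t$ is symmetric.
\end{proof}

We now change the symmetry of $\Ver$ by the sign $(-1)^{|\lambda||\mu|}$ on
$V_\lambda\otimes V_\mu$, and write $U$ for $V$ with this symmetry. Thus
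$U^{\otimes n}=V^{\otimes n}\otimes\sgn$. Graded objects obey the usual sign rule, and
$X[i]$ is $X$ placed in degree $i$. Put $S(X)=\bigoplus_n(X^{\otimes n})_{\Sigma_n}$,
with coinvariants taken in $\Ver$, and
$$
Y=(U^{\otimes2})_{\Sigma_2}=\Phi(\Lambda^2V),\qquad A=S(Y[1])\otimes S(U).
$$

\begin{lemma}\label{L: Finite}
The algebra $A$ is the image under $\Phi$ of $\Lambda(\Lambda^2V)\otimes\Lambda(V)$.
All its simple summands are $V_\lambda$ with $\lambda$ small.

Let $\mu$ be small and self-conjugate, with diagonal hooks of lengths
$2\alpha_1+1>\dots>2\alpha_d+1$. Then $V_\mu$ occurs exactly once in $A$. It lies in
$\Lambda^a(\Lambda^2V)\otimes\Lambda^dV$, where $a=\sum\alpha_i$.
\end{lemma}

\begin{proof}
For $b\leq m+1<p$, the module $\Lambda^bV$ is cut out of $V^{\otimes b}$ by an
idempotent, and it vanishes for $b=m+1$. This identifies $S(U)$. For $L=\Lambda^2V$,
consider the presentation
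$$
\Lambda^{a-2}L\otimes L\otimes L\to\Lambda^{a-1}L\otimes L\to\Lambda^aL\to0 .
$$
All weights here have entries between $0$ and $m+1$. So the modules are semisimple and
tilting, and $\Phi$ preserves exactness. The same presentation holds for the powers of
$Y[1]$ in $\Ver$. Induction on $a$ identifies $S(Y[1])$.

Let $x_1,\dots,x_m$ be a basis of $V$, and $x_{il}=x_i\wedge x_l\in L$. The monomials of
$\Lambda(L)\otimes\Lambda(V)$ correspond to symmetric $m\times m$ matrices of zeros and
ones, with the $x_i$ on the diagonal. The weight of a monomial is its vector of row
sums. Hence all dominant weights $\nu$ are small.

By the Gale--Ryser theorem, such a $\nu$ is dominated by its conjugate, and if $\nu$ is
self-conjugate, the only matrix is its Young diagram. Consequently $\mu$ is a maximal
weight, of multiplicity one. Its weight space is spanned by
\begin{equation}\label{E: Highest}
\prod_{i=1}^d\big(x_{i,i+1}\cdots x_{i,i+\alpha_i}\otimes x_i\big). \qedhere
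\end{equation}
\end{proof}

We call a representation of $\Sigma_p$ in $\Ver$ \textbf{projective} if the multiplicity
space of each $V_\lambda$ is a projective module.

\begin{lemma}\label{L: Frobenius}
\leavevmode
\begin{enumerate}
\item[\upshape(a)] $U^{\otimes p}$ is the direct sum of a projective representation and
$J\otimes D$. Here $H_i(\Sigma_p;D)$ is $0$ for $i<m$, and $\F$ for $i=m$.
\item[\upshape(b)] $Y[1]^{\otimes p}$ is the direct sum of a projective representation
and its $J^2$-isotypic part.
\item[\upshape(c)] The symmetry of $J[m]\otimes J[m]$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A partition of $p$ that is not a hook is a $p$-core, so its simple module is
projective. The only hook of size $p$ in the alcove is $(m+2,1^{m-1})$. The simple
modules in the principal block are $D_i=D^{(p-i,1^i)}$, for $0\leq i\leq p-2$, and
$D_i\otimes\sgn=D_{p-2-i}$. Hence $D=D_{m-1}\otimes\sgn=D_m$.

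The Brauer tree of the block is a line. So, for $i\leq p-2$, the $i$th term of the
minimal projective resolution of $\F$ is the projective cover of the self-dual module
$D_i$. This gives the homology of $D$.

(b) Up to a shift and a sign twist, $Y[1]^{\otimes p}$ is a summand of
$U^{\otimes p}\otimes U^{\otimes p}$ with the diagonal action. Apply (a).

(c) For the original symmetry, an invertible object is interchanged with itself by its
dimension. As $J=\det\otimes S^{m+1}V$, this is $\binom{p-1}{m-1}\equiv(-1)^{m-1}$. Our
change of symmetry contributes $(-1)^p$, and the shift contributes $(-1)^m$. The product
is $1$.
\end{proof}

\section{Extended Powers}

Group homology with coefficients in $\Ver$ is computed separately on each multiplicity
space. For $X=U$ or $X=Y[1]$, put
$$
\HH(X)=\bigoplus_{n\geq0}H_*(\Sigma_n;X^{\otimes n}),
$$
graded by total degree. The inclusions $\Sigma_n\times\Sigma_{n'}\subseteq\Sigma_{n+n'}$
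make this a graded commutative algebra in $\Ver$. The groups $H_0$ form the subalgebra
$S(X)$.

Write $X^{\otimes p}=P\oplus N$ as in Lemma \ref{L: Frobenius}, with $P$ projective. For
$t\geq1$, let $Q_t(X)\subseteq\HH(X)$ be the image of
$H_*(\Sigma_p\wr\Sigma_t;N^{\otimes t})$.

\begin{lemma}\label{L: Generation}
The algebra $\HH(X)$ is generated by $X$ and the $Q_t(X)$. Moreover:
\begin{enumerate}
\item[\upshape(a)] $Q_t(U)$ is a sum of copies of $J^t$, in degrees $\geq mt$;
\item[\upshape(b)] $Q_t(Y[1])$ is a sum of copies of $J^{2t}$, in degrees $\geq pt+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n>1$. If $p\nmid n$, then $\Sigma_{n-1}$ has index prime to $p$, so
$H_*(\Sigma_n;X^{\otimes n})$ is decomposable. If $n=pt$, then $\Sigma_p\wr\Sigma_t$ has
index prime to $p$, so its homology surjects onto that of $\Sigma_n$. Expand
$(P\oplus N)^{\otimes t}$. The mixed terms are induced from subgroups
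$(\Sigma_p\wr\Sigma_i)\times(\Sigma_p\wr\Sigma_{t-i})$ with $0<i<t$, and give decomposable
classes. The term $N^{\otimes t}$ gives $Q_t(X)$.

It remains to treat $P^{\otimes t}$. By projectivity, the inclusion $P\to X^{\otimes p}$
factors through the representation induced from $X^{\otimes p}$ on the trivial group.
Hence $P^{\otimes t}\to X^{\otimes pt}$ factors through the representation induced from
the subgroup $\Sigma_t\subseteq\Sigma_p\wr\Sigma_t$. That subgroup lies in a Young
subgroup $(\Sigma_t)^p$ of $\Sigma_{pt}$, so these classes too are decomposable. Generation
follows by induction on $n$.

The isotypic statements are clear. By Lemma \ref{L: Frobenius} and the K\"unneth formula,
the normal subgroup $(\Sigma_p)^t$ has no homology in $(J\otimes D)^{\otimes t}$ below
degree $mt$. This proves (a). In (b), the part of degree $pt$ lies in $S(Y[1])$, and that
algebra contains no copy of $J^{2t}$, by Lemmas \ref{L: Types} and \ref{L: Finite}.
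\end{proof}

Let $z=H_m(\Sigma_p;J\otimes D)\cong J[m]$, a subobject of $\HH(U)$. It is not nilpotent:

\begin{lemma}\label{L: Powers}
For $k\geq0$ and $0\leq d\leq m$, the multiplication
$z^{\otimes k}\otimes\Lambda^dV\to\HH(U)$ is injective.
\end{lemma}

\begin{proof}
Let $C_p\subseteq\Sigma_p$ be a Sylow subgroup. Write $D$ as the sum of a free $C_p$-module
and a module $D'$ with no free summand. The norm of $C_p$ annihilates $D'$. As $m\geq1$, we
can lift $z$ to a copy $\zeta$ of $J$ in $H_m(C_p;J\otimes D')$. Put
$$
E=(C_p)^k\ \subseteq\ G=(\Sigma_p\wr\Sigma_k)\times\Sigma_d\ \subseteq\ \Sigma_{kp+d}.
$$
The multiplication is the corestriction of $\zeta^{\otimes k}\otimes\Lambda^dV$ from $E$ to
$\Sigma_{kp+d}$. These classes have coefficients in the $E$-summand
$T=(J\otimes D')^{\otimes k}\otimes\Lambda^dV$. We follow the corestriction by the transfer
to $G$ and apply the double coset formula. The term for $GgE$ begins with the transfer from
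$E$ to $E\cap g^{-1}Gg$.

The transfer from $H_*(E;T)$ to any proper subgroup is zero. It suffices to see this for a
subgroup $E'$ of index $p$. One of the $k$ factors $C_p$ is not contained in $E'$, and then
$E=C_p\times E'$. The transfer factors through the map on $H_*(E';-)$ induced by the norm
$T_{C_p}\to T$, which vanishes.

So only those $g$ with $gEg^{-1}\subseteq G$ contribute. Since $d<p$, every $p$-cycle in $G$
is supported on one of the $k$ blocks. Hence such a $g$ permutes the blocks, and $g\in G$.

We are left with the corestriction from $E$ to $G$. It maps our classes onto
$$
H_{km}\big(G;(J\otimes D)^{\otimes k}\otimes\Lambda^dV\big)
=(z^{\otimes k})_{\Sigma_k}\otimes\Lambda^dV,
$$
a direct summand of $H_{km}(G;U^{\otimes(kp+d)})$. By Lemma \ref{L: Frobenius}(c),
$\Sigma_k$ acts trivially on $z^{\otimes k}$. The composite is therefore injective.
\end{proof}

\section{Odd Torsion}\label{A: Odd}

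\begin{theorem}\label{T: Cycles}
Let $p=2m+1$ be a prime, $k\geq0$, and $m>\alpha_1>\dots>\alpha_d\geq0$, where $d\geq0$. Put
$$
n=kp+\sum(2\alpha_i+1),\qquad j=km+\sum\alpha_i .
$$
The integral cycle $\eta_m^k\,\eta_{\alpha_1}\cdots\eta_{\alpha_d}$ has non-zero class in
$h_j(M_n;\F_p)$. If $(k+d)^2>n$, its class in $h_j(M_n;\Z)$ has finite order divisible by $p$.
\end{theorem}

\begin{proof}
Let $\mu$ be the self-conjugate partition with diagonal hooks $2\alpha_i+1$, which is small,
and put $a=\sum\alpha_i$. Consider the hyperhomology
$$
K=\bigoplus_{l\geq0}H_*\big(\Sigma_l;\,C(M_l;\F)\otimes U^{\otimes l}\big).
$$
The join makes $K$ an algebra in $\Ver$. A cycle $c$ in $M_l$ defines a morphism
$e_c\colon U^{\otimes l}\to K$, which is zero if $c$ is a boundary. Translates of $c$ give
the same image, and $e_{cc'}$ is the product of $e_c$ and $e_{c'}$.

\emph{Step 1: A spectral sequence.} Filter by the number of edges. The stabiliser of a
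matching with $b$ edges is $(\Sigma_2\wr\Sigma_b)\times\Sigma_{l-2b}$, and it acts on the
orientation through the sign of $\Sigma_b$. Since $p$ is odd, Shapiro's lemma gives a
multiplicative spectral sequence
$$
E^1=\HH(Y[1])\otimes\HH(U)\ \Longrightarrow\ K .
$$
The filtration of a class is the number of factors $Y[1]$. Differentials lower the total
degree by one and strictly lower the filtration.

Let $A_\mu$ be the copy of $V_\mu$ in $A\subseteq E^1$. By Lemmas \ref{L: Finite} and
\ref{L: Powers}, the product $A_\mu z^k$ is a non-zero subobject of $E^1$. It has type
$V_\mu\otimes J^k$, filtration $a$ and total degree $j$.

\emph{Step 2: No differential hits $A_\mu z^k$.} By Lemma \ref{L: Generation}, $E^1$ is
spanned by products of a simple summand of $A$ with some factors $Q_{t_i}(U)$ and some
factors $Q_{s_i}(Y[1])$. Suppose that such a product has type $V_\mu\otimes J^k$. By Lemmas
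\ref{L: Types} and \ref{L: Finite}, the summand of $A$ is $A_\mu$, and
$\sum t_i+2\sum s_i=k$. Since $p=2m+1$, the total degree is at least
$$
a+m\sum t_i+\sum(ps_i+1)=j+\sum(s_i+1).
$$
If there are no factors $Q_{s_i}(Y[1])$, the filtration is $a$. Otherwise, the total degree
is at least $j+2$. So this isotypic part of $E^1$ has nothing of filtration above $a$ in
total degree $j+1$.

\emph{Step 3: The image of $e_{\eta_m}$ contains $z$.} The object $z$ has filtration $0$,
so it maps to $K$. By Lemma \ref{L: Simplex}, this map factors through
$$
H_m(\Sigma_p;\Delta\otimes U^{\otimes p})=\big(H_m(\Delta)\otimes U^{\otimes p}\big)_{\Sigma_p},
$$
and the image of this group in $K$ is that of $e_{\eta_m}$.

\emph{Step 4: The cycle $c=\eta_{\alpha_1}\cdots\eta_{\alpha_d}$ represents $A_\mu$.} The
morphism $e_c$ has filtration $a$. Its leading term in $E^1$ is $\Phi(f)$, where
$$
f\colon V^{\otimes|\mu|}\to\Lambda^a(\Lambda^2V)\otimes\Lambda^dV
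$$
multiplies along the edges of $c$ and over its unmatched vertices. In the factor
$\eta_{\alpha_i}$, place $x_i$ at every vertex $u_l$, and $x_{i+l}$ at the vertex $v_l$.
Then $f$ returns the vector \eqref{E: Highest}, multiplied by the unit
$\pm\prod(\alpha_i+1)!$. Hence $f$ projects onto the summand $L(\mu)$.

This projection splits. Indeed, the numbers $\mu_i+m-i$ lie between $0$ and $p-1$, so any
other partition with the same residues modulo $p$ is larger in size. By the linkage
principle, $L(\mu)$ is alone in its block of polynomial modules. It follows that
$U^{\otimes|\mu|}$ has a subobject which $\Phi(f)$ maps isomorphically onto $A_\mu$.

By Steps 3 and 4, the image of $e_{\eta_m^kc}$ contains a subobject with leading term
$A_\mu z^k$. By Steps 1 and 2, this subobject is non-zero in $K$. Therefore $\eta_m^kc$ is
not a boundary modulo $p$.

Finally, $n-2j=k+d$. If $(k+d)^2>n$, then $h_j(M_n;\Z)$ is finite by Theorem
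\ref{T: Rational}(a), and our class is not divisible by $p$ in it.
\end{proof}

\begin{theorem}\label{T: Matching}
Let $p=2m+1$ be a prime. The group $\tilde H_{m(m+3)/2-1}(M_{m^2+4m+2};\Z)$ contains an
element of order $p$. If $p\geq7$, the homology of $M_n$ contains such an element for every
$n\geq p(p+1)$.
\end{theorem}

\begin{proof}
For the first claim, take the cycle $\eta_m^2\eta_{m-1}\cdots\eta_1\eta_0$. Here $k+d=m+2$,
$n=(m+2)^2-2$ and $j=m(m+3)/2$.

For the second, choose a set of $d$ odd numbers below $p$ whose sum $w$ is congruent to $n$.
The empty set, the singletons and the pairs $\{1,i\}$ give every residue except $2$, and
$\{1,3,p-2\}$ gives $2$. Write $n=kp+w$. If $d=0$, then $k>p$ and $k^2>n$. If $d>0$, then
$k\geq p$ and $w<dp$, so $(k+d)^2>kp+2kd>n$.
\end{proof}

\begin{example}
For $p=3,5,7,11,13$, the first claim concerns $M_7$, $M_{14}$, $M_{23}$, $M_{47}$, $M_{62}$,
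in agreement with \cite{Bouc} and \cite{Jon}. The next case is $17$-torsion in
$\tilde H_{43}(M_{98})$. For $p=3$ and $p=5$, torsion for all large $n$ is in \cite{SW} and
\cite{Jon}.
\end{example}

\begin{lemma}\label{L: Odd squares}
For every odd prime $p$ and every $k\geq1$, the class of $\eta_m^{2k}$ is non-zero in
$h_{k(p-1)}(M_{2kp};\F_p)$, and comes from an integral cycle in $M_{kp,kp}$.
\end{lemma}

\begin{proof}
In $k$ of the factors, regard the $u_i$ as rows and the $v_i$ as columns. In the other $k$,
do the opposite. The join then lies in $M_{kp,kp}\subseteq M_{2kp}$. Apply Theorem
\ref{T: Cycles}.
\end{proof}

\section{Even Torsion}

In this section, all coefficients are in characteristic $2$.

\begin{definition}
An $\F_2\Sigma_n$-module is \textbf{spinorial} if $1+c+c^2$ acts as zero for every
$3$-cycle $c$.
\end{definition}

Non-zero spinorial modules exist for every $n$. Take the Clifford algebra of the root
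lattice $A_{n-1}$ modulo $2$. Its generators satisfy $\gamma_i^2=1$ and
$\gamma_i\gamma_{i+1}+\gamma_{i+1}\gamma_i=1$, and the other pairs commute. So
$c=\gamma_i\gamma_{i+1}$ satisfies $1+c+c^2=0$, and the $\gamma_i$ obey the Coxeter
relations. This is the familiar source of the basic spin module; see \cite{Ben}.

\begin{lemma}\label{L: Spin vanishing}
Let $T$ be spinorial, and let $G=\prod\Sigma_{n_s}$ be a Young subgroup. Then $H_i(G;T)=0$
for $i<\sum\lfloor n_s/4\rfloor$. If some $n_s\equiv3\pmod4$, then $H_i(G;T)=0$ for all $i$.
\end{lemma}

\begin{proof}
For $0\leq e\leq3$, the subgroup $(\Sigma_4\wr\Sigma_b)\times\Sigma_e$ has odd index in
$\Sigma_{4b+e}$. So we may replace each factor of $G$ by such a subgroup. If $e=3$ occurs,
there is then a normal subgroup of order $3$ with no coinvariants in $T$, and all homology
vanishes.

In general, there is a normal subgroup $(\Sigma_4)^b$, with $b=\sum\lfloor n_s/4\rfloor$. The
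homology of any $b-1$ of its factors is a spinorial module for the remaining one, and so has
no coinvariants. By induction on $b$ and the Hochschild--Serre spectral sequence,
$H_i((\Sigma_4)^b;T)=0$ for $i<b$.
\end{proof}

\begin{lemma}\label{L: Spin classes}
If $n\not\equiv3\pmod4$ and $T$ is a non-zero spinorial $\F_2\Sigma_n$-module, then
$H_{\lfloor n/4\rfloor}(\Sigma_n;T)\neq0$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. The augmented chain complex of the full
simplex on $n\geq1$ vertices is acyclic. It gives a spectral sequence
$$
E^1_{a,i}=H_i(\Sigma_a\times\Sigma_{n-a};T)\ \Longrightarrow\ 0,
$$
to which we apply Lemma \ref{L: Spin vanishing}.

Let $n=4k+1$. The columns $a\equiv2,3\pmod4$ vanish, and so do the rows $i<k$. Hence the
corestriction $d^1\colon H_k(\S_{4k};T)\to H_k(\Sigma_{4k+1};T)$ is bijective, where
$\S_{4k}$ is the stabiliser $\Sigma_{4k}$ of a vertex.

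Let $n=4k+2$. The rows $i<k$ vanish, so $E^1_{2,k}\to E^1_{1,k}\to E^1_{0,k}$ is exact. Put
$B=H_k(\Sigma_{4k};T)\neq0$, and let $\tau$ be the transposition of the last two vertices.
Then $E^1_{2,k}=B/(1+\tau)B$, and $E^1_{1,k}\cong B$ by the previous case. The first map is
induced by $1+\tau$, which is nilpotent and so not surjective. Hence $E^1_{0,k}\neq0$.

Let $n=4k$. The odd columns vanish, and so do the rows $i<k-1$. The group
$E^1_{2,k-1}=H_{k-1}(\Sigma_{4k-2};T_{\Sigma_2})$ is non-zero by induction, and no
differential hits it. So $d^2$ embeds it in $E^1_{0,k}$.
\end{proof}

\begin{lemma}\label{L: Even boards}
For all $k,l\geq1$, there is a $j\leq k+l$ with $h_j(M_{4k+1,2l};\F_2)\neq0$.
\end{lemma}

\begin{proof}
Let $n=4k+1$, and let $T$ be a non-zero spinorial $\F_2\Sigma_n$-module. Let $K_b$ be a
complex computing the hyperhomology of $\Sigma_n\times\Sigma_b$ with coefficients in
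$C(M_{n,b})\otimes T$. It suffices to show that $H_{k+l}(K_{2l})\neq0$. Filtering by the
number $a$ of edges gives a spectral sequence whose $a$th column is
$$
H_*(\Sigma_a\times\Sigma_{n-a};T)\otimes H_*(\Sigma_{b-a};\F_2),
$$
with total degree raised by $a$.

By Nakaoka's theorem (\cite{Nak}; see also \cite{CLM}), $\bigoplus_bH_*(\Sigma_b;\F_2)$ is a
polynomial algebra. Each generator lies in the homology of some $\Sigma_{2^e}$, in degree at
least $2^e-1$. There is one generator for $e=0$, and multiplication by it is the
stabilisation map. There is also a generator in $H_1(\Sigma_2)$. Hence stabilisation is
injective, and its cokernel $\bar H_*(b)$ in $H_*(\Sigma_b;\F_2)$ is zero for odd $b$. For
even $b$, it vanishes below degree $b/2$ and is non-zero in that degree.

The cone of the filtered map $K_{2l-1}\to K_{2l}$ therefore has $a$th column
$$
H_*(\Sigma_a\times\Sigma_{n-a};T)\otimes\bar H_*(2l-a).
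$$
This is zero for odd $a$. By Lemma \ref{L: Spin vanishing}, it is also zero for
$a\equiv2\pmod4$. For $a\equiv0\pmod4$, it lies in total degrees at least
$a+k+(l-a/2)$, which exceeds $k+l+1$ unless $a=0$.

By Lemma \ref{L: Spin classes}, column $0$ contains a non-zero class of degree $k+l$, and we
have just seen that no differential can hit it. This class lifts to column $0$ of $K_{2l}$,
which is a subcomplex. So $H_{k+l}(K_{2l})\neq0$.
\end{proof}

\begin{theorem}\label{T: Chessboard}
Every prime occurs as torsion in the homology of a chessboard complex. For odd $p$ it occurs
in $M_{p^2,p^2}$, and $2$ occurs in $M_{13,10}$.
\end{theorem}

\begin{proof}
For odd $p$, Lemma \ref{L: Odd squares} with $k=p$ gives a class in
$h_{p(p-1)}(M_{p^2,p^2};\Z)$ that is non-zero modulo $p$. This group is finite by Theorem
\ref{T: Rational}(b).

For $p=2$, take $k=3$ and $l=5$ in Lemma \ref{L: Even boards}. The groups
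$h_j(M_{13,10};\Z)$ are finite for all $j\leq8$, by Theorem \ref{T: Rational}(b). By the
universal coefficient theorem, one of them has even order.
\end{proof}

For determinantal ideals we need square boards.

\begin{lemma}\label{L: Even squares}
For every $k\geq1$, there are $N\leq4k$ and $j\leq N-k$ with $h_j(M_{N,N};\F_2)\neq0$.
\end{lemma}

\begin{proof}
By Lemma \ref{L: Even boards} with $l=2k$, there are $N\leq4k$ and $j\leq N-k$ with
$h_j(M_{N+1,N};\F_2)\neq0$. Choose such a pair with $N$ least. Sorting the matchings by
their edge in the last row gives an exact sequence
$$
h_j(M_{N,N};\F_2)\to h_j(M_{N+1,N};\F_2)\to h_{j-1}(M_{N,N-1};\F_2)^{\oplus N}.
$$
The last term vanishes by the choice of $N$.
\end{proof}

\section{Determinantal Ideals}

High-degree syzygies of $2\times2$ minors force high-degree syzygies of larger minors.

\begin{lemma}\label{L: Specialisation}
Let $\F$ be any field and $r\geq1$. Let $R'$ and $R$ be the polynomial rings of generic
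square matrices of sizes $N$ and $N+r-1$, or of generic symmetric matrices of these sizes.
If $\Tor_j^{R'}(R'/I_2,\F)$ is non-zero in degree $n$, then $\Tor_j^R(R/I_{r+1},\F)$ is
non-zero in some degree $\geq n$.
\end{lemma}

\begin{proof}
Define $R\to R'$ by sending the upper left block of size $r-1$ to the identity matrix, the
off-diagonal blocks to zero, and the lower right block to the matrix of $R'$. Invert the
determinant of the upper left block, and take the entries of its Schur complement as new
variables. Then $I_{r+1}$ becomes the ideal of $2\times2$ minors in the new variables, and
$R\to R'$ specialises the remaining ones. Hence a free resolution of $R/I_{r+1}$ specialises
to a free resolution of $R'/I_2$.

Give each variable of $R$ the weight $0$, $1$ or $2$, according to how many of its two
indices are among the last $N$. The map $R\to R'$ and the ideal $I_{r+1}$ are homogeneous
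for this weight. Take the minimal resolution of $R/I_{r+1}$, graded by both degree and
weight. Its $j$th term must have a generator of weight $2n$, and such a generator has degree
at least $n$.
\end{proof}

\begin{theorem}\label{T: Betti}
Let $p$ be a prime and $t\geq2$. For all large $N$, the ideal of $t\times t$ minors of a
generic $N\times N$ matrix has a Betti number that is larger in characteristic $p$ than in
characteristic $0$. For odd $p$, the same holds for a generic symmetric matrix.

With $r=t-1$, it suffices that $N\geq r^2p^2+r-1$ for odd $p$, that $N\geq16r^2+r-1$ for
$p=2$, and that $N\geq2r^2p^2+r-1$ in the symmetric case.
\end{theorem}

\begin{proof}
We first find $j$ and $n>j+r\sqrt j$ such that the $j$th $\Tor$ for $2\times2$ minors is
non-zero in degree $n$ in characteristic $p$.

For odd $p$, apply Lemma \ref{L: Odd squares} with $k=r^2p$, and put $j=k(p-1)$ and $n=kp$.
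This gives such a class for the generic matrix of size $kp$, and for the symmetric matrix of
size $2kp$. Here $n-j=k=r\sqrt{kp}>r\sqrt j$.

For $p=2$, apply Lemma \ref{L: Even squares} with $k=4r^2$. This gives such a class for the
generic matrix of some size $n\leq16r^2$. Here $j\leq3k$, so that
$n-j\geq k>r\sqrt{3k}\geq r\sqrt j$.

By Lemma \ref{L: Specialisation}, $\Tor_j^R(R/I_t,\F_p)$ is non-zero in a degree above
$j+r\sqrt j$, once the size of the matrix has been increased by $r-1$. This persists for
larger matrices, because the $\Tor$ for a smaller matrix is a direct summand of that for a
larger one. In characteristic $0$, there is no $\Tor_j$ in that degree, by Theorem
\ref{T: Rational}(c).

Finally, determinantal rings are free over $\Z$, so no graded Betti number decreases from
characteristic $0$ to characteristic $p$. The $j$th Betti number of $R/I_t$ is therefore
strictly larger in characteristic $p$.
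\end{proof}

\end{document}
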